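\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\mult}{\mathop{\rm mult}\nolimits}
\newcommand{\OO}{{\cal O}}
\newcommand{\EE}{{\cal E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\mm}{{\mathfrak m}}

\begin{document}

\begin{center}
\large\bf Adjunction and canonical thresholds\\
on arbitrary non-singular Fano complete intersections
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}\small
Let $F$ be any non-singular complete intersection of dimension $M$ and
index $r$. We prove that on a resolution of any subvariety of
codimension $l$ in $F$ the adjoint system $|K+\max(r-l,l+1)H|$ is
non-empty. This gives an optimal bound for the Fujita invariants of
subvarieties. It follows that for $r\geqslant 3$ the global canonical
threshold of the hyperplane class equals one, and that for $2r>M$ all
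spaces of rational curves on $F$ have the expected dimension. No
condition of general position is imposed, and the codimension of $F$
is arbitrary.

Bibliography: 16 titles.
\end{quote}

\noindent Key words: Fano variety, complete intersection, canonical
threshold, adjoint linear system, rational curve.\vspace{0.2cm}

\noindent MSC: 14J45, 14M10, 14E05

\section*{Introduction}

{\bf 0.1. Statement of the main result.} We work over ${\mathbb C}$.
Throughout the paper
$$
F=\{f_1=\dots=f_k=0\}\subset\PP^{M+k}
$$
is a non-singular complete intersection of dimension $M\geqslant 3$,
where $k\geqslant 1$ and $\deg f_i=d_i\geqslant 2$. The letter $H$
denotes the hyperplane class and all its pull-backs. Thus $K_F=-rH$,
where
$$
r=M+1-\sum_{i=1}^k(d_i-1)\leqslant M
$$
is the {\it index} of $F$. The variety is Fano when $r\geqslant 1$.

In \cite{P17} Pukhlikov bounds the singularities of divisors on $F$,
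for $r=1$, by means of hypertangent divisors. That method needs
regularity conditions at every point, so it applies to a general $F$,
and it becomes weaker as the codimension $k$ grows. Here we use a
different method, which needs only the non-singularity of $F$ and
does not depend on $k$.

For an irreducible subvariety $Y\subset F$ of positive dimension let
$Y^+\to Y$ be a resolution of singularities. The {\it Fujita
invariant}
$$
\tau(Y)=\min\{t\in{\mathbb R}\,|\,K_{Y^+}+tH\mbox{ is pseudo-effective}\}
$$
does not depend on the resolution. For a non-singular linear section
of codimension $l$ it equals $r-l$.\vspace{0.1cm}

{\bf Theorem 0.1.} {\it Let $Y\subset F$ be an irreducible subvariety
of codimension $l$, $1\leqslant l\leqslant M-1$. Then
$$
|K_{Y^+}+\max(r-l,\,l+1)H|\neq\emptyset.
$$
Consequently,}
\begin{equation}\label{main}
\tau(Y)\leqslant\max\bigl(r-l,\ \min(l,M-l)+1\bigr).
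\end{equation}

Nothing is assumed about the degree or the singularities of $Y$. The
estimate (\ref{main}) is optimal for all $M$, $r$ and $l$: it is
attained on Fermat hypersurfaces (Subsection 2.2). When the first term
of the maximum is large, the extremal subvarieties can be
described.\vspace{0.1cm}

{\bf Theorem 0.2.} {\it If $\tau(Y)=r-l>\frac{M}{2}+1$, then $Y$ is the
section of $F$ by a linear subspace of codimension $l$.}\vspace{0.3cm}

{\bf 0.2. Canonical thresholds.} Conjecture 0.1 of \cite{P17} says that
on a {\it general} $F$ of index 1 the pair $(F,\frac1nD)$ is canonical
for every effective divisor $D\sim nH$. From index 3 on, this holds for
{\it every} non-singular $F$, and in a stronger form. We write
$a(E,F)$ for the discrepancy and $\mm_o$ for the ideal sheaf of a
point $o$.\vspace{0.1cm}

{\bf Theorem 0.3.} {\it Let $r\geqslant 3$. For every effective divisor
$D\sim nH$, every exceptional prime divisor $E$ over $F$ and every
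point $o\in F$,
$$
\ord_ED\leqslant n\bigl(a(E,F)-(r-3)\ord_E\mm_o\bigr).
$$
In particular, the pair $(F,\frac1nD)$ is canonical, and}
\begin{equation}\label{mult}
\mult_oD\leqslant n\Bigl(1+\sum_{i=1}^k(d_i-1)\Bigr).
\end{equation}

The estimate (\ref{mult}) replaces the product $d_1\cdots d_k$, which
B\'ezout's theorem gives, by a sum. It is an equality for a
hyperplane section of a hypersurface which is a cone with vertex $o$.

In index 1 the method compares arbitrary divisors with mobile ones.
Recall that $\mathop{\rm mct}(F)\geqslant 1$ means that
$\ord_E\Sigma\leqslant n\cdot a(E,F)$ for all mobile systems
$\Sigma\subset|nH|$ and all exceptional divisors $E$. By \cite{Zh} this
is true for every non-singular $F$ of index 1 with
$M\geqslant 10k$.\vspace{0.1cm}

{\bf Theorem 0.4.} {\it Let $r=1$ and $\mathop{\rm mct}(F)\geqslant 1$.
Then every prime divisor $D\sim nH$ satisfies
$\ord_ED\leqslant(n+2)\,a(E,F)$ for all exceptional prime divisors $E$
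over $F$.}\vspace{0.1cm}

The conjecture has $n$ in place of $n+2$, and we do not prove it. Nor
do we prove that all non-singular Fano complete intersections carry
K\"ahler--Einstein metrics. The main results of this paper concern
higher index.\vspace{0.3cm}

{\bf 0.3. Fibrations and rational curves.} Let $F\dashrightarrow S$ be a
dominant rational map with irreducible general fibre $Y$, and
$\dim S=l$. Pukhlikov's programme for varieties of higher index
\cite{P16} compares such maps with linear projections. Theorems 0.1
and 0.2 immediately give the following numerical
comparison.\vspace{0.1cm}

{\bf Corollary 0.1.} {\it If $1\leqslant l\leqslant\frac{r-1}{2}$, then
$\tau(Y)\leqslant r-l$, which is the value for a general linear
projection onto $\PP^l$. If moreover $r-l>\frac M2+1$, then equality
forces the general fibre to be a linear section of $F$.}\vspace{0.1cm}

A proof of non-rationality would need the same inequality for $l=r$,
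which is outside this range.

Let $\mathop{\rm Mor}\nolimits_e(\PP^1,F)$ be the scheme of morphisms
of degree $e$.\vspace{0.1cm}

{\bf Theorem 0.5.} {\it Let $2r>M$. Then $\tau(Y)\leqslant r$ for every
subvariety $Y\subset F$ of positive dimension. For every
$e\geqslant 1$, each irreducible component of
$\mathop{\rm Mor}\nolimits_e(\PP^1,F)$ has dimension $re+M$, and its
general member is a free curve.}\vspace{0.1cm}

In the language of Manin's conjecture, $F$ has no subvarieties whose
Fujita invariant exceeds its own. For $2r\leqslant M$ both claims of
Theorem 0.5 fail for the Fermat hypersurface.\vspace{0.3cm}

{\bf 0.4. The structure of the paper.} In Section 1 we show that the
emptiness of one adjoint system forces cohomology to vanish also in
negative twists, where the Kawamata--Viehweg theorem says nothing.
These are exactly the groups that occur in the Koszul complex of the
Jacobian matrix of $F$. In Section 2 we deduce Theorems 0.1 and
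0.3--0.5. In Section 3 we prove Theorem 0.2.\vspace{0.3cm}

{\bf 0.5. Historical remarks.} Producing adjoint forms on a subvariety
by restricting twisted differential forms is the method of Ein
\cite{Ein} and Voisin \cite{Vo}. They use forms on the universal
family. For a {\it very general} $F$ this gives
$|K_{Y^+}+(r+l)H|\neq\emptyset$. In the Fano range Theorem 0.1 is at
least as strong and holds for every non-singular $F$. Cohomological
arguments with twisted forms on a fixed non-singular hypersurface were
used by Beheshti and Starr \cite{BS} to study rational surfaces. The
induction in Subsection 1.1 is of the kind familiar from
Castelnuovo--Mumford regularity.

For hypersurfaces, the canonicity claim of Theorem 0.3 follows by
inversion of adjunction from the estimates of Cheltsov \cite{Ch} and of
de Fernex, Ein and Musta\c t\u a \cite{dFEM}, and (\ref{mult}) is
obvious. The content of that theorem lies in higher codimension.
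K\"ahler--Einstein metrics on general Fano complete intersections of
all multidegrees were obtained in \cite{CDG}, where the case of all
non-singular ones is stated as a conjecture.

Riedl and Yang \cite{RY} proved that spaces of rational curves have
the expected dimension on general hypersurfaces of index at least 3.
For arbitrary non-singular hypersurfaces and complete intersections,
the circle method \cite{BV,BVY} gives the dimension when the number of
variables is exponential in the degree. It also gives irreducibility,
which we do not consider. For lines on arbitrary non-singular
hypersurfaces a linear range was reached by Beheshti and Riedl
\cite{BR}. The passage from Fujita invariants to rational curves in
Subsection 2.4 is due to Lehmann and Tanimoto \cite{LT}.


\section{Vanishing in negative twists}

In this section we prove a vanishing statement for adjoint bundles
(Subsection 1.1) and describe the complex to which it will be applied
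(Subsection 1.2). For a sheaf ${\cal L}$ we write
${\cal L}(j)={\cal L}\otimes\OO(jH)$. We use the Kawamata--Viehweg
theorem in the following form: on a non-singular projective variety
$H^i(\OO(K+A))=0$ for $i>0$ if the divisor $A$ is nef and
big.\vspace{0.3cm}

{\bf 1.1. Descent of the vanishing.}\vspace{0.1cm}

{\bf Proposition 1.1.} {\it Let $W$ be a non-singular irreducible
projective variety with a morphism to a projective space which is
generically finite onto its image. Let $B$ be a nef divisor on $W$ and
${\cal L}=\OO(K_W+B)$. Let $l\geqslant 0$ and $t\geqslant l+1$ be
integers. If $H^0(W,{\cal L}(t))=0$, then}
$$
H^i(W,{\cal L}(j))=0\quad\mbox{for}\quad 0\leqslant i\leqslant l,
\quad j\leqslant t-i.
$$

{\bf Proof.} For $i=0$ the claim holds because $H$ is effective. This
settles the case $l=0$, and we argue by induction on $l$.

Let $l\geqslant 1$. The hypothesis implies that $\dim W\geqslant 1$.
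Let $Z\subset W$ be the pull-back of a general hyperplane. It is
non-singular by Bertini's theorem, and each of its components is
generically finite onto its image. Set ${\cal L}_Z=\OO_Z(K_Z+B|_Z)$.
By adjunction we have the exact sequences
\begin{equation}\label{res}
0\to{\cal L}(j)\to{\cal L}(j+1)\to{\cal L}_Z(j)\to 0,
\qquad j\in{\mathbb Z}.
\end{equation}
Since $t-1\geqslant 1$, the group $H^1({\cal L}(t-1))$ vanishes by
Kawamata--Viehweg. Hence $H^0({\cal L}_Z(t-1))=0$. Applying the
induction hypothesis to each component of $Z$, with the integers
$l-1$ and $t-1$, we get
$$
H^{i-1}({\cal L}_Z(j))=0\quad\mbox{for}\quad 1\leqslant i\leqslant l,
\quad j\leqslant t-i.
$$
By (\ref{res}), the map $H^i({\cal L}(j))\to H^i({\cal L}(j+1))$ is
injective for these $i$ and $j$. So $H^i({\cal L}(j))$ embeds into
$H^i({\cal L}(t-i+1))$. The latter group is zero by Kawamata--Viehweg,
because $t-i+1\geqslant 1$. Q.E.D.\vspace{0.3cm}

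{\bf 1.2. The complex of the Jacobian matrix.} Let $\PP^{M+k}$ be the
space of lines in a vector space $V$, and set
$$
{\cal Q}=\bigoplus_{a=1}^k\OO_F(d_a-1).
$$
Since $F$ is non-singular, the differentials $df_1,\dots,df_k$ embed
${\cal Q}^*$ into $V^*\otimes\OO_F$ as a subbundle. Denote the quotient
by $\EE$. Its fibre at a point is the dual of the tangent space to the
affine cone over $F$. The Euler sequence takes the form
$$
0\to\Omega^1_F(1)\to\EE\to\OO_F(1)\to 0,
$$
where the last map is the contraction $\iota_x$ with the tautological
section $x$ of $V\otimes\OO_F(1)$. Therefore, for $p\geqslant 1$,
\begin{equation}\label{euler}
\Omega^p_F(p)=\ker\bigl(\iota_x\colon\Lambda^p\EE\to
\Lambda^{p-1}\EE\otimes\OO_F(1)\bigr).
\end{equation}
This map has constant rank, so (\ref{euler}) is preserved by any
pull-back.

The definition of $\EE$ gives the Koszul resolution
\begin{equation}\label{koszul}
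0\to{\cal C}_p\to\dots\to{\cal C}_1\to{\cal C}_0\to\Lambda^p\EE\to 0,
\qquad {\cal C}_i=S^i{\cal Q}^*\otimes\Lambda^{p-i}V^*.
\end{equation}
As all $d_a\geqslant 2$, {\it the bundle ${\cal C}_i$ is a direct sum
of line bundles $\OO_F(j)$ with $j\leqslant -i$.}\vspace{0.1cm}

{\bf Lemma 1.1.} {\it Let $\mu\colon W\to F$ be a morphism from a
projective variety, ${\cal N}$ a line bundle on $W$ and
$p\geqslant 0$.

{\rm (i)} If $H^i({\cal N}(j))=0$ for $0\leqslant i\leqslant p$ and
$j\leqslant -i$, then $H^0(\mu^*\Lambda^p\EE\otimes{\cal N})=0$.

{\rm (ii)} If $H^i({\cal N}(j))=0$ for $1\leqslant i\leqslant p$ and
all $j$, then the sequence
$$
\bigoplus_{a}\Lambda^{p-1}V^*\otimes H^0({\cal N}(1-d_a))\to
\Lambda^pV^*\otimes H^0({\cal N})\to
H^0(\mu^*\Lambda^p\EE\otimes{\cal N})\to 0
$$
is exact. The first map is $(\beta_a)\mapsto\sum df_a\wedge\beta_a$,
and $\Lambda^{-1}V^*=0$.}\vspace{0.1cm}

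{\bf Proof.} The sequence (\ref{koszul}) consists of vector bundles,
so it stays exact when we pull it back and tensor it with ${\cal N}$.
Denote the resulting terms by ${\cal C}'_i$ and split the sequence into
short exact sequences. The map
$H^0({\cal C}'_0)\to H^0(\mu^*\Lambda^p\EE\otimes{\cal N})$ is
surjective if $H^i({\cal C}'_i)=0$ for $1\leqslant i\leqslant p$. Its
kernel is the image of $H^0({\cal C}'_1)$ if $H^{i-1}({\cal C}'_i)=0$
for $2\leqslant i\leqslant p$. Both claims follow. Q.E.D.


\section{Adjoint divisors}

In this section we prove Theorem 0.1 (Subsection 2.1) and check that it
is optimal (Subsection 2.2). Then we derive the statements on
canonical thresholds (Subsection 2.3) and on rational curves
(Subsection 2.4).\vspace{0.3cm}

{\bf 2.1. Proof of Theorem 0.1.} We prove a more precise claim. Fix a
point $o\in F$. Choose the resolution $\mu\colon Y^+\to Y\subset F$ so
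that $\mm_o\cdot\OO_{Y^+}=\OO(-E_o)$ for an effective divisor $E_o$,
which is zero if $o\notin Y$. The hyperplanes through $o$ generate
$\OO(H-E_o)$, so the divisor $H-E_o$ is nef.\vspace{0.1cm}

{\bf Proposition 2.1.} {\it Let $s,t$ be integers such that
$$
0\leqslant s\leqslant M-l-1,\qquad t\geqslant l+1,\qquad
s+t\geqslant r-l.
$$
Then $|K_{Y^+}+tH+s(H-E_o)|\neq\emptyset$.}\vspace{0.1cm}

{\bf Proof.} Set $m=M-l=\dim Y$. Pulling back differential forms gives
a non-zero homomorphism
$$
\theta\colon\mu^*\Omega^m_F\to\OO(K_{Y^+}).
$$
Let $\Gamma$ be a component of $E_o$ of multiplicity $\nu\geqslant 1$.
Local coordinates $z_1,\dots,z_M$ on $F$ centred at $o$ vanish along
$\Gamma$ to order at least $\nu$. Hence each form
$\mu^*(dz_{i_1}\wedge\dots\wedge dz_{i_m})$ vanishes along $\Gamma$ to
order at least
$$
m\nu-1\geqslant(m-1)\nu\geqslant s\nu.
$$
So $\theta$ takes values in $\OO(K_{Y^+}-sE_o)$.

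Put ${\cal L}=\OO(K_{Y^+}+s(H-E_o))$. The exterior product identifies
the dual of $\Omega^m_F$ with $\Omega^l_F(r)$. Using (\ref{euler}), we
can therefore regard $\theta$ as a non-zero element of
\begin{equation}\label{theta}
H^0\bigl(\mu^*(\Omega^l_F(l))\otimes{\cal L}(r-l-s)\bigr)\subset
H^0\bigl(\mu^*\Lambda^l\EE\otimes{\cal L}(r-l-s)\bigr).
\end{equation}
Assume that $H^0({\cal L}(t))=0$. Since $r-l-s\leqslant t$,
Proposition 1.1 with $B=s(H-E_o)$ shows that
${\cal N}={\cal L}(r-l-s)$ satisfies the hypothesis of Lemma 1.1 (i)
for $p=l$. Thus the right hand side of (\ref{theta}) is zero, a
contradiction. Q.E.D.\vspace{0.1cm}

The spaces $H^0(\OO(K_{Y^+}+tH))$ do not depend on the resolution, so
the case $s=0$ is the first claim of Theorem 0.1.

For $j\geqslant 1$ the number $h^0(\OO(K_{Y^+}+jH))$ equals the Euler
characteristic, which is a polynomial in $j$ of degree exactly $m$. It
cannot vanish at all of $j=1,\dots,m+1$. Hence
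\begin{equation}\label{triv}
\tau(Y)\leqslant M-l+1.
\end{equation}
Together with the first claim this gives (\ref{main}). Q.E.D. for
Theorem 0.1.\vspace{0.3cm}

{\bf 2.2. The estimate is optimal.} Let $F\subset\PP^{M+1}$ be the
Fermat hypersurface of degree $M+2-r$. A general linear section of
codimension $l$ has $\tau=r-l$.

For $l\leqslant M/2$, divide the $M+2$ coordinates into $l+1$ groups,
each with at least two elements. Set the sum of the powers in each
group equal to zero. An irreducible component $Y$ of the resulting set
has codimension $l$ in $F$ and is the join of $l+1$ varieties lying in
independent linear subspaces. It is birational to a $\PP^l$-bundle on
whose fibres $H$ is the hyperplane class. So $\tau(Y)\geqslant l+1$.

In particular, $F$ contains a linear subspace of dimension
$p=\lfloor M/2\rfloor$. For $l>M/2$ it therefore contains a linear
subspace $Y$ of dimension $M-l$, and $\tau(Y)=M-l+1$. Thus
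(\ref{main}) is attained for every $l$.

If $2r\leqslant M$, then $\tau(\PP^p)=p+1>r$. Morphisms of degree $e$
to this subspace form a family of dimension $(p+1)e+p$, which exceeds
$re+M$ for large $e$. So the hypothesis of Theorem 0.5 cannot be
weakened.\vspace{0.3cm}

{\bf 2.3. Proof of Theorems 0.3 and 0.4.} We apply Proposition 2.1 to
divisors. Recall that $\mathop{\rm Pic}F={\mathbb Z}H$. Set
$s=\max(r-3,0)$, so that $s\leqslant M-2$.\vspace{0.1cm}

{\bf Lemma 2.1.} {\it Let $D\sim nH$ be a prime divisor, $E$ an
exceptional prime divisor over $F$ and $o\in F$ a point. There is an
effective divisor $D'\sim(n+2+s-r)H$, not containing $D$, such that}
$$
\ord_ED'\geqslant\ord_ED-a(E,F)+s\cdot\ord_E\mm_o.
$$

{\bf Proof.} Choose a birational morphism $\pi\colon F^+\to F$ from a
non-singular projective variety such that $E$ is a divisor on $F^+$,
the strict transform $D^+$ is non-singular and
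$\mm_o\cdot\OO_{F^+}=\OO(-E_o)$ is invertible. The divisor
$A=2H+s(H-E_o)$ is nef and big.

By Proposition 2.1 with $l=1$ and $t=2$, the bundle
$\OO(K_{D^+}+A|_{D^+})$ has a non-zero section. Since
$H^1(\OO(K_{F^+}+A))=0$, this section extends to $F^+$. We obtain an
effective divisor
$$
R\sim K_{F^+}+D^++A
$$
that does not contain $D^+$. Put $D'=\pi_*R\sim(n+2+s-r)H$. Then
$$
R-\pi^*D'=K_{F^+/F}+(D^+-\pi^*D)-sE_o,
$$
because the two sides are linearly equivalent and $\pi$-exceptional.
Compare the coefficients of $E$ and use $R\geqslant 0$.
Q.E.D.\vspace{0.1cm}

Let $r\geqslant 3$. We fix $E$ and $o$ and prove the inequality of
Theorem 0.3 by induction on $n$. For $n=0$ there is nothing to prove.
The inequality is additive in $D$, so we may assume that $D$ is prime.
Now $s=r-3$, and Lemma 2.1 gives an effective divisor $D'\sim(n-1)H$
with
$$
\ord_ED\leqslant\ord_ED'+a(E,F)-(r-3)\ord_E\mm_o.
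$$
The induction hypothesis for $D'$ completes the step. For the blow up
of the point $o$ we have $a(E,F)=M-1$ and $\ord_E\mm_o=1$. So
$\mult_oD\leqslant n(M+2-r)$, which is (\ref{mult}). Q.E.D. for
Theorem 0.3.\vspace{0.1cm}

Let $r=1$. Lemma 2.1 gives $D'\sim(n+1)H$. For a general hyperplane
section $\Delta$, the divisors $D'$ and $D+\Delta$ have no common
component. They span a mobile pencil $\Sigma\subset|(n+1)H|$, and
$$
\ord_ED-a(E,F)\leqslant\ord_E\Sigma\leqslant(n+1)\,a(E,F).
$$
Q.E.D. for Theorem 0.4.\vspace{0.3cm}

{\bf 2.4. Proof of Theorem 0.5.} If $2r>M$, then
$\min(l,M-l)+1\leqslant r$. So (\ref{main}) gives $\tau(Y)\leqslant r$
for proper subvarieties, and $\tau(F)=r$.

We use two standard facts on morphisms $g$ from $\PP^1$ to a
non-singular projective variety $X$ \cite[Chapter II, \S\S 1, 3]{Ko}.
First, every component of the space of morphisms passing through $g$
has dimension at least $-\deg g^*K_X+\dim X$, with equality if $g$ is
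free. Second, a general member of a family covering $X$ is free.

Let ${\cal R}$ be an irreducible component of
$\mathop{\rm Mor}\nolimits_e(\PP^1,F)$. Let $Y$ be the closure of the
union of its curves, and $l\geqslant 0$ the codimension of $Y$. General
members of ${\cal R}$ lift to a family of morphisms
$g\colon\PP^1\to Y^+$ that covers $Y^+$. A general lift is free, and
the pseudo-effective class $K_{Y^+}+rH$ has non-negative degree on it.
Therefore
$$
re+M\leqslant\dim{\cal R}\leqslant-\deg g^*K_{Y^+}+M-l\leqslant re+M-l.
$$
Hence $l=0$, a general member of ${\cal R}$ is free and
$\dim{\cal R}=re+M$. Q.E.D.


\section{The case of equality}

In this section we prove Theorem 0.2. We first collect some facts about
linear sections (Subsection 3.1). Then we show that in the extremal
case the form $\theta$ has constant coefficients (Subsection 3.2).
Finally, we estimate the linear span of $Y$
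(Subsection 3.3).\vspace{0.3cm}

{\bf 3.1. Linear sections.}\vspace{0.1cm}

{\bf Lemma 3.1.} {\it Let $\Pi\subset\PP^{M+k}$ be a linear subspace of
codimension $c<M/2$.

{\rm (i)} The scheme $F\cap\Pi$ is an irreducible normal variety of
codimension $c$ in $F$.

{\rm (ii)} If $c<l<M/2$, then
$H^0(F\cap\Pi,\Omega^l_F(l)|_{F\cap\Pi})=0$.}\vspace{0.1cm}

{\bf Proof.} (i) This is well known; we recall the argument. The pairs
(a point of $F$, a hyperplane tangent to $F$ at that point) form the
bundle of lines in ${\cal Q}^*\subset V^*\otimes\OO_F$. Its projection
to the dual projective space is finite, since ${\cal Q}$ is ample. The
hyperplanes containing $\Pi$ form a space of dimension $c-1$. So $F$
and $\Pi$ meet transversally outside a set of dimension at most $c-1$.

Every component of $F\cap\Pi$ has dimension at least
$M-c\geqslant c+1$. Thus $F\cap\Pi$ is a complete intersection,
non-singular in codimension one. It is normal and connected, hence
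irreducible.

(ii) First let $c=0$. We have $H^i(\OO_F(j))=0$ for $0<i<M$, so
Lemma 1.1 (ii) applies on $F$. It shows that a section of
$\Omega^l_F(l)\subset\Lambda^l\EE$ is the image of some
$\alpha\in\Lambda^lV^*$. By (\ref{euler}), $\iota_x\alpha$ maps to zero
in $\Lambda^{l-1}\EE\otimes\OO_F(1)$. The same lemma, with $p=l-1$ and
${\cal N}=\OO_F(1)$, gives
\begin{equation}\label{ident}
\iota_x\alpha=\sum_{a:\ d_a=2}df_a(x)\wedge\eta_a,\qquad
\eta_a\in\Lambda^{l-2}V^*.
\end{equation}
Both sides are linear in $x$ and $F$ spans $\PP^{M+k}$. So this is an
identity between polynomial differential forms on $V$. The right hand
side is closed, whereas $d(\iota_x\alpha)=l\alpha$. Hence $\alpha=0$.

For $c>0$ we use Flenner's theorem \cite[Satz 8.11]{Fl}: on a
non-singular complete intersection of dimension $M$ one has
$H^i(\Omega^p_F(j))=0$ for all $j$ if $0<i<M$, $i+p\neq M$ and
$i\neq p$. It gives $H^i(\Omega^l_F(l-i))=0$ for
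$1\leqslant i\leqslant c$. By (i), the sheaf $\OO_{F\cap\Pi}$ is
resolved by the Koszul complex of the $c$ linear equations of $\Pi$.
Hence every section of $\Omega^l_F(l)$ over $F\cap\Pi$ extends to $F$,
and so is zero. Q.E.D.\vspace{0.3cm}

{\bf 3.2. The form $\theta$ is constant.} Assume that
$t=\tau(Y)=r-l>\frac M2+1$. By (\ref{triv}) we have $l<M/2$. It follows
that $t\geqslant l+2$ and $\dim Y\geqslant 2$. Put
$\omega=\OO(K_{Y^+})$. By the definition of $\tau$, the class
$K_{Y^+}+tH$ is not big and $H^0(\omega(t-1))=0$.

Let $1\leqslant i\leqslant l$. Proposition 1.1, applied with $t-1$ in
place of $t$, gives $H^i(\omega(j))=0$ for $j\leqslant t-1-i$. Larger
$j$ are positive, so the Kawamata--Viehweg theorem applies to them.
Thus
\begin{equation}\label{all}
H^i(\omega(j))=0\quad\mbox{for}\quad 1\leqslant i\leqslant l
\mbox{ and all }j.
\end{equation}

{\bf Lemma 3.2.} {\it The space $H^0(\omega(t))$ is
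one-dimensional.}\vspace{0.1cm}

{\bf Proof.} It is non-zero by Theorem 0.1. Suppose that it contains a
pencil. After blowing up $Y^+$ we obtain a surjective morphism
$\varphi\colon Y^+\to\PP^1$ such that $L-P$ is effective, where
$L=K_{Y^+}+tH$ and $P$ is the class of a fibre.

A component $\Phi$ of a general fibre is a resolution of a subvariety
of codimension $l+1$ in $F$. By (\ref{main}), the Fujita invariant of
that subvariety is at most $\max(t-1,\frac M2+1)<t$. Hence
$L|_\Phi=K_\Phi+tH$ is big. Therefore $L+bP$ is big for $b\gg0$, and so
is
$$
(b+1)L=(L+bP)+b(L-P).
$$
This is a contradiction. Q.E.D.\vspace{0.1cm}

Let $\sigma$ generate $H^0(\omega(t))$, and consider the section
$\theta$ from (\ref{theta}) with $s=0$. By (\ref{all}) and
Lemma 1.1 (ii), it is the image of $\alpha\otimes\sigma$ for some
$\alpha\in\Lambda^lV^*$.\vspace{0.3cm}

{\bf 3.3. End of the proof of Theorem 0.2.} By (\ref{euler}) and
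(\ref{theta}) we have $\iota_x\theta=0$. Apply Lemma 1.1 (ii) with
$p=l-1$ and ${\cal N}=\omega(t+1)$. We get
$$
\iota_x\alpha\otimes\sigma=\sum_a df_a\wedge\beta_a,\qquad
\beta_a\in\Lambda^{l-2}V^*\otimes H^0(\omega(t+2-d_a)).
$$
If $d_a\geqslant 3$, then $\beta_a=0$. If $d_a=2$, then
$\beta_a=\eta_a\otimes\sigma$ for a constant form $\eta_a$. Cancelling
$\sigma$, we obtain an identity of the form (\ref{ident}) for all $x$ in
the cone over $Y$. It is linear in $x$, so it holds on the linear span
$\Pi$ of $Y$.

By (\ref{euler}), the form $\alpha$ therefore defines a section of
$\Omega^l_F(l)$ over $F\cap\Pi$. This section is non-zero at a general
point of $Y$, because $\theta\neq 0$. By Lemma 3.1 (ii), the
codimension of $\Pi$ is at least $l$.

Choose a linear subspace $\Pi'\supset\Pi$ of codimension exactly $l$.
By Lemma 3.1 (i), $F\cap\Pi'$ is an irreducible variety of the same
dimension as $Y$. It contains $Y$, so $Y=F\cap\Pi'$. Q.E.D. for
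Theorem 0.2.

\begin{thebibliography}{99}\small

\bibitem{BR} Beheshti R. and Riedl E., Linear subspaces of
hypersurfaces, Duke Math. J. {\bf 170} (2021).

\bibitem{BS} Beheshti R. and Starr J., Rational surfaces in index-one
Fano hypersurfaces, J. Algebraic Geom. {\bf 17} (2008).

\bibitem{BV} Browning T. and Vishe P., Rational curves on smooth
hypersurfaces of low degree, Algebra Number Theory {\bf 11} (2017).

\bibitem{BVY} Browning T., Vishe P. and Yamagishi S., Rational curves
on complete intersections and the circle method, preprint (2024).

\bibitem{CDG} Campo L., DeVleming K. and Duarte Guerreiro T.,
K-stability of complete intersections, arXiv:2608.09293.

\bibitem{Ch} Cheltsov I., Log canonical thresholds on hypersurfaces,
Sb. Math. {\bf 192} (2001).

\bibitem{Ein} Ein L., Subvarieties of generic complete intersections,
Invent. Math. {\bf 94} (1988).

\bibitem{dFEM} de Fernex T., Ein L. and Musta\c t\u a M., Bounds for log
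canonical thresholds with applications to birational rigidity, Math.
Res. Lett. {\bf 10} (2003).

\bibitem{Fl} Flenner H., Divisorenklassengruppen quasihomogener
Singularit\"aten, J. Reine Angew. Math. {\bf 328} (1981).

\bibitem{Ko} Koll\'ar J., Rational curves on algebraic varieties,
Springer, 1996.

\bibitem{LT} Lehmann B. and Tanimoto S., Geometric Manin's conjecture
and rational curves, Compos. Math. {\bf 155} (2019).

\bibitem{P16} Pukhlikov A.\,V., Birational geometry of Fano
hypersurfaces of index two, Math. Ann. {\bf 366} (2016).

\bibitem{P17} Pukhlikov A.\,V., Canonical and log canonical thresholds
of Fano complete intersections, arXiv:1704.00021.

\bibitem{RY} Riedl E. and Yang D., Kontsevich spaces of rational curves
on Fano hypersurfaces, J. Reine Angew. Math. {\bf 748} (2019).

\bibitem{Vo} Voisin C., On a conjecture of Clemens on rational curves on
hypersurfaces, J. Differential Geom. {\bf 44} (1996).

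\bibitem{Zh} Zhuang Z., Birational superrigidity and K-stability of Fano
complete intersections of index one, arXiv:1802.08389.

\end{thebibliography}

\end{document}
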